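\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[round]{natbib}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\1{\mathbf{1}}
\def\rme{\mathrm e}
\def\rmi{\mathrm i}
\def\rmd{\mathrm d}
\def\mca{\mathcal{A}}
\def\mcs{\mathcal{S}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Per}{Per}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Well-localized Riesz bases of wavelets\\ with irrational dilation factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
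This paper deals with wavelet bases of $L^2(\R)$ whose dilation factor $a>1$ is an arbitrary real number. Daubechies asked whether such a basis can be well localized in time and frequency when $a$ is irrational. For orthonormal bases the answer is known to be negative. We settle the question for Riesz bases, where the answer is different. A well-localized Riesz basis with $L$ generators exists if and only if $a$ is algebraic and $p_a(1)$ divides $L$, where $p_a$ is the minimal polynomial of $a$ over $\Z$. The generators can then be chosen smooth and either band-limited or compactly supported. For instance, one generator is enough for $\sqrt2$ and for the golden ratio, while no finite number is enough for a transcendental factor.
\end{abstract}

\textbf{Keywords.} Riesz wavelet, irrational dilation, wavelet set, Thiran filter, gap labelling

\section{Introduction}

The dilation factor of a wavelet basis sets its frequency resolution. Factors smaller than $2$, such as $2^{1/n}$ for $n$ bands per octave, give a finer analysis than the dyadic one. Every real factor $a>1$ admits an orthonormal wavelet whose Fourier transform is the indicator function of a set \citep{DaiLarson}, but such a wavelet is not even integrable. Every factor also admits tight frames of Schwartz functions, but these are redundant. The difficulty is to obtain localization without redundancy.

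For a rational factor $a=r/s$ in lowest terms, \citet{Auscher92} constructed orthonormal bases with $r-s$ Schwartz generators. \citet[Chapter~1]{Daubechies} asked whether orthonormal wavelet bases with good time-frequency localization exist for irrational $a$. \citet{ChuiShi} ruled them out when all the powers $a^j$, $j\ge1$, are irrational, and \citet{Bownik03} ruled them out for every irrational $a$. For integer and rational factors, localization also imposes divisibility conditions on the number of generators \citep{Auscher95,BownikSpeegle}. We refer to \citet[Problem~3.4]{BownikRzeszotnik} and \citet{Bownik25} for the problem of characterizing the admissible dilations. Localized bases with irrational factors such as the golden ratio have been obtained only by replacing the integer translations with aperiodic sets \citep{GazeauPatera,Andrle}.

These negative results use orthogonality. They do not apply to Riesz bases, which are still stable and non-redundant, and whose dual basis need not be a wavelet system. As far as we know, Daubechies' question for Riesz bases has not been decided for any irrational factor, in either direction. We answer it for every real $a>1$ and every number of generators.

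A determinant in our construction resembles the closed form of Thiran's half-sample delay filter \citep{Thiran} discovered by \citet{ACGR} in their study of Hilbert pairs of wavelets. On the unit circle this filter is a multiple of $\cos^n\vartheta\pm\rmi\sin^n\vartheta$, and it does not vanish because its two terms are in quadrature. The same expression is the determinant of a crossover between $n$ frequency bands, which makes it possible to smooth $n$ band edges at once. We work first with rectangular filters, for which the relations between successive scales telescope. The smoothing of rectangular wavelets goes back to Meyer's wavelet and was developed, for orthonormal bases, by \citet{HWW} and \citet{DaiLarson}. Our proof of necessity relies on the gap labelling principle for almost periodic operators \citep{JohnsonMoser,Bellissard}.

Section~\ref{sec:main} gives the definitions and the main theorem. The arithmetic obstruction is derived in Section~\ref{sec:obstruction}. Section~\ref{sec:construction} shows that there is no other obstruction, and Section~\ref{sec:examples} contains explicit examples. The proofs are collected in the Appendices.

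\section{Well-localized Riesz wavelets}
\label{sec:main}

\subsection{Wavelet systems with a real dilation factor}

We write $\hat f(\xi)=\int f(x)\rme^{-2\pi\rmi x\xi}\,\rmd x$. Let $a>1$ and let $\Psi=(\psi^1,\dots,\psi^L)$ be a family of $L\ge1$ complex-valued functions in $L^2(\R)$. Set
\[
\psi^\ell_{j,k}(x)=a^{j/2}\psi^\ell(a^jx-k)\;,\qquad j,k\in\Z,\quad 1\le\ell\le L\;.
\]

\begin{defn}[Well-localized Riesz wavelet]
The family $\Psi$ is a \emph{Riesz wavelet} with dilation $a$ if the operator $S_\Psi:c\mapsto\sum c^\ell_{j,k}\psi^\ell_{j,k}$ is an isomorphism from $\ell^2$ onto $L^2(\R)$. It is \emph{well localized} if, for some $\delta>0$, each generator $\psi$ has a continuous Fourier transform and satisfies
\[
N_\delta(\psi):=\sup_{\xi\ne0}\frac{|\hat\psi(\xi)|}{\min(|\xi|^{\delta},|\xi|^{-1/2-\delta})}<\infty\;.
\]
\end{defn}

This requirement is weak. The Haar wavelet satisfies it. So does every Schwartz generator of a Riesz basis, because the boundedness of $S_\Psi$ forces $\hat\psi(0)=0$ \citep{ChuiShi93}. Let $\mcs_0$ be the space of functions $\psi$ with $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. The next result shows that the precise meaning of localization does not matter.

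\begin{prop}\label{prop:classes}
For given $a>1$ and $L\ge1$, the following assertions are equivalent.
\begin{enumerate}[label=(\roman*)]
\item There is a well-localized Riesz wavelet with dilation $a$ and $L$ generators.
\item There is one whose generators belong to $\mcs_0$.
\item For every $M\ge1$, there is one whose generators belong to $C_c^\infty(\R)$ and have $M$ vanishing moments.
\end{enumerate}
\end{prop}
\begin{proof}
See Appendix~\ref{app:main}.
\end{proof}

\subsection{The admissible dilation factors}

When $a$ is algebraic, $p_a$ denotes its minimal polynomial with coprime integer coefficients. It need not be monic. Since $a\ne1$, the integer $p_a(1)$ is not zero.

\begin{thm}\label{thm:main}
Let $a>1$ and $L\ge1$. A well-localized Riesz wavelet with dilation $a$ and $L$ generators exists if and only if $a$ is algebraic and $p_a(1)$ divides $L$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:classes} we may restrict to generators in $\mcs_0$. Necessity follows from Theorem~\ref{thm:density} and Lemma~\ref{lem:arith}. Sufficiency follows from Lemma~\ref{lem:arith}, Theorem~\ref{thm:tile} and Proposition~\ref{prop:smooth}.
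\end{proof}

\begin{cor}
The dilation factors of well-localized Riesz wavelets are exactly the algebraic numbers $a>1$. The least number of generators is $|p_a(1)|$.
\end{cor}

\section{An arithmetic obstruction}
\label{sec:obstruction}

Sampling at scale $j$ aliases frequencies that differ by a multiple of $a^j$. All these differences lie in the ring
\[
\Gamma=\Z[a,a^{-1}]\;.
\]
Let $\chi_x$ be the multiplication by $\1_{[0,x]}$. The \emph{density} of an operator $A$ on $L^2(\R)$ is
\[
\dens(A)=\lim_{x\to\infty}x^{-1}\Tr(\chi_xA\chi_x)\;,
\]
when the traces and the limit exist. Scale $j$ contains $La^j$ wavelets per unit length, so the scales $j<0$ should span a space of density $L/(a-1)$. Localization forces this number to be one of the aliasing frequencies.

\begin{thm}\label{thm:density}
Let $\Psi$ be a Riesz wavelet with $L$ generators in $\mcs_0$. Let $E$ be the orthogonal projection onto the closed span of the $\psi^\ell_{j,k}$ with $j<0$. Then
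\[
\dens(E)=\frac{L}{a-1}\qquad\text{and}\qquad\dens(E)\in\Gamma\;.
\]
\end{thm}
\begin{proof}
See Appendix~\ref{app:obstruction}.
\end{proof}

\begin{lem}\label{lem:arith}
The following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $L/(a-1)\in\Gamma$;
\item $a$ is algebraic and $p_a(1)$ divides $L$;
\item $L/(a-1)\in\Z[a]$.
\end{enumerate}
\end{lem}
\begin{proof}
See Appendix~\ref{app:obstruction}.
\end{proof}

\section{Construction of smooth generators}
\label{sec:construction}

We start from rectangular filters. Write $\Per f(\xi)=\sum_{n\in\Z}f(\xi+n)$.

\begin{defn}[Generic tile]
An \emph{$L$-tile} is a finite union $W$ of bounded intervals $[e,e')$, at positive distance from $0$, such that
\[
\sum_{j\in\Z}\1_W(a^j\xi)=1\quad(\xi\ne0)\qquad\text{and}\qquad\Per\1_W=L\;.
\]
It is \emph{generic} if none of its endpoints belongs to the field $\Q(a)$.
\end{defn}

The construction has two steps.
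\begin{enumerate}[label=\textbf{Step \arabic*},leftmargin=*]
\item Find a generic $L$-tile.
\item Smooth the jumps of its indicator function while keeping a Riesz basis.
\end{enumerate}

We begin with Step~2, which explains why genericity is needed. \citet[Proposition~1]{ACGR} proved that Thiran's filter of order $N$ is
\[
D_N(z)=\frac{z^{-N}}{2(2N+1)}\left[(1+z^{1/2})^{2N+1}+(1-z^{1/2})^{2N+1}\right].
\]
For $z=\rme^{4\rmi\vartheta}$ and $n=2N+1$, this is $\cos^n\vartheta\pm\rmi\sin^n\vartheta$ times a factor of constant modulus. Now let $n\ge1$ be arbitrary, and let $J_n(u)$ be the matrix of the map
\[
(x_0,\dots,x_{n-1})\mapsto(ux_{n-1},x_0,\dots,x_{n-2})\;.
\]
Expanding the determinant gives
\begin{equation}\label{eq:det}
\det\bigl(\cos\vartheta\,I+\sin\vartheta\,J_n(u)\bigr)=\cos^n\vartheta+(-1)^{n-1}u\sin^n\vartheta\;.
\end{equation}
For $u=\rmi$ we recover the same expression, and its squared modulus is
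\begin{equation}\label{eq:quadrature}
\cos^{2n}\vartheta+\sin^{2n}\vartheta\ge2^{1-n}\;.
\end{equation}
Hence $n$ bands can be exchanged cyclically through invertible matrices. Genericity guarantees that aliasing arranges the band edges of a tile in finite cycles, and we place one such matrix on each cycle.

\begin{prop}\label{prop:smooth}
If a generic $L$-tile exists, then there is a Riesz wavelet with dilation $a$ and $L$ generators in $\mcs_0$.
\end{prop}
\begin{proof}
See Appendix~\ref{app:smooth}.
\end{proof}

\begin{rem}
For $n\ge3$, the matrix in~\eqref{eq:det} is not unitary when $\cos\vartheta\sin\vartheta\ne0$. This is where a Riesz basis has more freedom than an orthonormal basis.
\end{rem}

The arithmetic condition enters in Step~1.

\begin{thm}\label{thm:tile}
If $L/(a-1)\in\Z[a]$, then a generic $L$-tile exists.
\end{thm}
\begin{proof}
See Appendix~\ref{app:tile}.
\end{proof}

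\section{Some examples}
\label{sec:examples}

Table~\ref{tab:L} gives the least number of generators for several factors.

\begin{table}[h]
\caption{Least number of generators of a well-localized Riesz wavelet.}
\label{tab:L}
\begin{center}
\begin{tabular}{l|ccccccccc}
\toprule
$a$ & $2$ & $3$ & $r/s$ & $2^{1/n}$ & $\frac{1+\sqrt5}2$ & $\frac{5+\sqrt5}2$ & $\sqrt3$ & $1+\sqrt2$ & $\pi$\\
\midrule
$L$ & $1$ & $2$ & $r-s$ & $1$ & $1$ & $1$ & $2$ & $2$ & none\\
\bottomrule
\end{tabular}
\end{center}
\end{table}

In two of these cases the tile is very simple. Let $(a,m)=(\sqrt2,3)$ or $(a,m)=(\frac{1+\sqrt5}2,2)$, and put $q=1/(a-1)$. Take a transcendental $\epsilon\in(0,1/3)$ and $K=[-a\epsilon,-\epsilon)$. Then
\[
W=K\cup\frac{m+K}{a}\cup(m+a+K)\cup\left([q-\epsilon,aq-a\epsilon)\setminus\Bigl((m+K)\cup\frac{m+a+K}{a}\Bigr)\right)
\]
is a generic $1$-tile made of six intervals. Up to dilation, its band edges form the single cycle
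\[
-\epsilon,\quad m-\epsilon,\quad m+a-\epsilon,\quad q-\epsilon,\quad \tfrac{m}{a}+1-\epsilon,\quad\tfrac ma-\epsilon\;.
\]
The smoothing therefore uses~\eqref{eq:det} with $n=6$.

\begin{rem}
The factors that admit a single well-localized generator are dense in $(1,\infty)$. Given $a_0>1$ and an integer $c\ge1$, set $b=\lfloor1/(a_0-1)-ca_0\rfloor$. The equation $1/(a-1)=ca+b$ has a root in $[a_0,a_0+1/c]$, and Lemma~\ref{lem:arith} applies to it. On the other hand, any given well-localized family is a Riesz wavelet for at most countably many factors.
\end{rem}

\section{Conclusion}

We have determined all pairs $(a,L)$ for which $L^2(\R)$ has a well-localized Riesz basis of wavelets. The only obstruction is that the density $L/(a-1)$ of the coarse scales must be an aliasing frequency. Thus the admissible factors are the algebraic numbers, whereas for orthonormal bases they are the rational numbers. Our generators are complex-valued, and we have not decided whether real-valued ones exist in every admissible case. We have not tried to optimize the Riesz bounds either.

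\appendix

\section{Proofs of Section~\ref{sec:main}}
\label{app:main}

\begin{proof}[Proof of Proposition~\ref{prop:classes}]
Suppose first that $|\hat\psi|\le\mu\1_{\Omega_m}$, where $\Omega_m=\{2^m\le|\xi|<2^{m+1}\}$ and $m\in\Z$. By the Parseval identity and the Cauchy--Schwarz inequality,
\begin{align*}
\sum_k|\langle f,\psi_{j,k}\rangle|^2
&=\int_0^{a^j}\Bigl|\sum_n\hat f(\xi+na^j)\overline{\hat\psi(a^{-j}\xi+n)}\Bigr|^2\rmd\xi\\
&\le2(2^m+1)\mu^2\int_{a^j\Omega_m}|\hat f|^2\;.
\end{align*}
Each point lies in at most $1+\log_a2$ of the sets $a^j\Omega_m$. Hence $\|S_\psi\|\le C_a(1+2^{m/2})\mu$. Splitting a general $\hat\psi$ along the sets $\Omega_m$, we obtain
\[
\|S_\Psi\|\le C_{a,\delta}\sum_\ell N_\delta(\psi^\ell)\;.
\]
Isomorphisms form an open set, so the Riesz wavelet property is preserved by perturbations that are small in any one of the norms $N_\delta$.

Assume (i). Cutting $\hat\psi^\ell$ off near $0$ and $\infty$, and then mollifying it, approximates $\psi^\ell$ in the norm $N_{\delta/2}$ by elements of $\mcs_0$. This gives (ii).

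Assume (ii), and write $\psi^\ell=g^{(M)}$ with $g\in\mcs_0$. If $g_n\in C_c^\infty(\R)$ tends to $g$ in the Schwartz topology, then $N_1(g_n^{(M)}-\psi^\ell)\to0$. This gives (iii), which clearly implies (i).
\end{proof}

\section{Proofs of Section~\ref{sec:obstruction}}
\label{app:obstruction}

\begin{proof}[Proof of Lemma~\ref{lem:arith}]
Suppose that $L/(a-1)=Q(a)$ with $Q\in\Z[x,x^{-1}]$. For large $N$, the polynomial $P(x)=x^N(L-(x-1)Q(x))$ has integer coefficients, vanishes at $a$ and satisfies $P(1)=L\neq0$. So $a$ is algebraic, and Gauss's lemma gives (ii). Next, write $p_a(x)-p_a(1)=(x-1)Q(x)$ with $Q\in\Z[x]$. Then $p_a(1)/(a-1)=-Q(a)$, so (ii) implies (iii). Finally, (iii) implies (i) trivially.
\end{proof}

\subsection{Technical results on the density}

For $R>0$, let $\Pi_R$ be the orthogonal projection onto the functions with Fourier transform supported in $[-R,R]$. Let $\mca^0_R$ be the set of operators given by finite sums
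\[
\hat{Af}(\xi)=\sum_{\gamma\in\Gamma}m_\gamma(\xi)\hat f(\xi-\gamma)\;,
\]
where $m_\gamma$ is smooth and vanishes unless $|\xi|\le R$ and $|\xi-\gamma|\le R$. This set is a $*$-algebra. Its elements satisfy $A=\Pi_RA\Pi_R$ and have the kernel
\begin{equation}\label{eq:kernel}
\sum_\gamma\check m_\gamma(x-y)\,\rme^{2\pi\rmi\gamma y}\;,
\end{equation}
where $\check m_\gamma$ is the inverse Fourier transform of $m_\gamma$. Let $\mca_R$ be the norm closure of $\mca_R^0$.

\begin{lem}\label{lem:trace}
The density is a bounded linear functional on $\mca_R$, and $\dens(AB)=\dens(BA)$. If $Y\in\mca_R$ has closed range, then the orthogonal projections onto $(\ker Y)^\perp$ and onto the range of $Y$ belong to $\mca_R$ and have the same density.
\end{lem}
\begin{proof}
The squared Hilbert--Schmidt norm of $\chi_x\Pi_R$ is $2Rx$. So, for $A\in\mca_R$, the operator $\chi_xA\chi_x$ has trace norm at most $2Rx\|A\|$. For $A\in\mca^0_R$, integrating~\eqref{eq:kernel} along the diagonal gives $\dens(A)=\int m_0$. If $B\in\mca_R^0$ has coefficients $m'_\gamma$, then
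\[
\dens(AB)=\sum_\gamma\int m_\gamma(\xi)m'_{-\gamma}(\xi-\gamma)\,\rmd\xi=\dens(BA)\;.
\]
The first assertion follows by continuity.

If $Y$ has closed range, the spectra of $Y^*Y$ and $YY^*$ lie in $\{0\}\cup[c,C]$ for some $c>0$. Take polynomials $P_n$ with $P_n(0)=0$ that tend to $1$ uniformly on $[c,C]$. Then $P_n(Y^*Y)$ and $P_n(YY^*)$ have the same density, and they converge in norm to the two projections.
\end{proof}

The next lemma is a form of the gap labelling theorem. We include a proof, which uses only standard properties of Fredholm determinants \citep{Simon}.

\begin{lem}\label{lem:gap}
If $E\in\mca_R$ is an orthogonal projection, then $\dens(E)\in\Gamma$.
\end{lem}
\begin{proof}
Choose a self-adjoint $B\in\mca_R^0$ with $\|B-E\|<1/4$. Let $F\in\mca_R$ be the spectral projection of $B$ on $(1/2,\infty)$. Then $\|F-E\|<1/2$, so Lemma~\ref{lem:trace} with $Y=FE$ gives $\dens(F)=\dens(E)$.

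The integer $1$ and the frequencies $\gamma$ occurring in $B$ generate a free subgroup of $\Gamma$. Let $\vec\gamma=(\gamma_1,\dots,\gamma_r)$ be a basis of it. For $\omega\in(\R/\Z)^r$, define $B_\omega$ by multiplying the coefficient $m_{n\cdot\vec\gamma}$ by $\rme^{2\pi\rmi n\cdot\omega}$, for each $n\in\Z^r$. By~\eqref{eq:kernel}, $B_{x\vec\gamma}=U_xBU_x^*$, where $U_xf=f(\cdot+x)$. The points $x\vec\gamma$ are dense in the torus by Kronecker's theorem. So every $B_\omega$ is self-adjoint, with spectrum within $1/4$ of $\{0,1\}$. Its spectral projection on $(1/2,\infty)$ is
\[
F_\omega=\frac1{2\pi\rmi}\oint_{|z-1|=1/2}(z-B_\omega)^{-1}\,\rmd z\;.
\]

Let $\theta$ be the multiplication by $\1_{(-\infty,0]}$. By~\eqref{eq:kernel}, the commutator $[\theta,B_\omega]$ is a Hilbert--Schmidt operator that depends continuously on $\omega$ in the Hilbert--Schmidt norm. By the resolvent identity, the same holds for $[\theta,F_\omega]$. Put $T_\omega=F_\omega\theta F_\omega$. Then
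\[
T_\omega-T_\omega^2=X_\omega^*X_\omega\;,\qquad X_\omega=(1-F_\omega)[\theta,F_\omega]\;.
\]
The function $(\rme^{2\pi\rmi z}-1)/(z-z^2)$ is entire, so $\rme^{2\pi\rmi T_\omega}-1$ is trace class and continuous in trace norm. Therefore $\Phi(\omega)=\det\rme^{2\pi\rmi T_\omega}$ is a continuous unimodular function on the torus. It can thus be written as
\[
\Phi(\omega)=\rme^{2\pi\rmi(n\cdot\omega+g(\omega))}\;,
\]
with $n\in\Z^r$ and $g$ real and continuous on the torus.

For $x\ge0$, we have $U_x^*T_{x\vec\gamma}U_x=T_0+\Delta_x$, where $\Delta_x=F\chi_xF$ is trace class. By Duhamel's formula, the logarithmic derivative of $s\mapsto\det\rme^{2\pi\rmi(T_0+s\Delta_x)}$ is $2\pi\rmi\Tr\Delta_x$. Hence
\[
\Phi(x\vec\gamma)=\Phi(0)\,\rme^{2\pi\rmi\Tr\Delta_x}\;.
\]
The function $x\mapsto\Tr\Delta_x=\Tr(\chi_xF\chi_x)$ is continuous and vanishes at $0$. It therefore equals $x\,n\cdot\vec\gamma+g(x\vec\gamma)-g(0)$. Since $g$ is bounded, $\dens(F)=n\cdot\vec\gamma\in\Gamma$.
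\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}}

Choose $R$ so that every $\hat\psi^\ell$ is supported in $\{1/R\le|\xi|\le R\}$. Set $M_jf=\sum_{k,\ell}\langle f,\psi^\ell_{j,k}\rangle\psi^\ell_{j,k}$. The Poisson formula gives
\[
\hat{M_jf}(\xi)=\sum_{\ell}\sum_{n\in\Z}\hat\psi^\ell(a^{-j}\xi)\,\overline{\hat\psi^\ell(a^{-j}\xi-n)}\,\hat f(\xi-na^j)\;.
\]
Thus $M_j\in\mca_R^0$ for $j\le0$. Moreover, $M_j$ only involves frequencies with $a^j/R\le|\xi|\le a^jR$. In particular, it changes the modulus of a frequency by a factor of at most $R^2$. Put
\[
M_-=\sum_{j<0}M_j\;,\qquad M_+=\sum_{j\ge0}M_j\;,\qquad M=M_-+M_+=S_\Psi S_\Psi^*\;.
\]
Let $V$ be the range of $E$. By the Riesz basis property, $M$ is invertible and $M_-$ has the closed range $V$.

\begin{proof}[Proof that $\dens(E)\in\Gamma$]
For any polynomial $P$, we have $M_+P(M)\Pi_\rho=0$ when $\rho$ is small enough. Since $M^{-1}$ is a norm limit of such $P(M)$, we get $\|M_+M^{-1}\Pi_\rho\|\to0$ as $\rho\to0$. As $(1-E)M_-=0$, we have $1-E=(1-E)M_+M^{-1}$. Hence
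\[
\|(1-E)\Pi_\rho\|\to0\quad\text{as}\quad\rho\to0\;.
\]
Let $\rho<R$, and let $G$ be a smooth Fourier multiplier with values in $[0,1]$, supported in $[-\rho,\rho]$ and equal to $1$ near $0$. For a polynomial $P$ with $P(0)=0$, consider
\[
A=P(M_-)(1-G)+G\;.
\]
Since $1-G$ vanishes near frequency $0$, only finitely many $M_j$ contribute to $A$. So $A\in\mca_R^0$. Furthermore,
\[
\|E-A\|\le\|E-P(M_-)\|+\|(1-E)\Pi_\rho\|\;.
\]
The first term can be made arbitrarily small because $M_-$ is nonnegative with closed range $V$. Thus $E\in\mca_R$, and Lemma~\ref{lem:gap} applies.
\end{proof}

\begin{proof}[Proof that $\dens(E)=L/(a-1)$]
Let $E_0$ be the orthogonal projection onto the range $V_0$ of $M_0$, which is closed. By Lemma~\ref{lem:trace}, $E_0\in\mca_R$. On $V_0$, the operator $M_0$ is invertible and commutes with integer translations. So the integer translates of the $L$ functions $M_0^{-1/2}\psi^\ell$ form an orthonormal basis of $V_0$. It follows that $\Tr(\chi_nE_0\chi_n)=nL$ for integers $n\ge1$, and $\dens(E_0)=L$.

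Let $E'$ be the orthogonal projection onto the closed span $V'$ of the scales $j\le0$. The space $V'$ is the topological direct sum of $V$ and $V_0$. So $Y=(1-E)E_0$ vanishes on $V_0^\perp$ and maps $V_0$ isomorphically onto $V'\ominus V$. Lemma~\ref{lem:trace} gives $\dens(E')=\dens(E)+L$.

On the other hand, $V'=\{f(a\,\cdot):f\in V\}$. Hence $\Tr(\chi_xE'\chi_x)=\Tr(\chi_{ax}E\chi_{ax})$, and $\dens(E')=a\dens(E)$. Comparing the two expressions gives the result.
\end{proof}

\section{Proofs of Section~\ref{sec:construction}}

\subsection{Proof of Proposition~\ref{prop:smooth}}
\label{app:smooth}

\subsubsection*{Cycles of band edges}

Let $W$ be a generic $L$-tile. Cut it at all points that are congruent modulo $1$ to one of its endpoints. Modulo $1$, two of the resulting intervals are either equal or disjoint, and each occurs $L$ times. We can therefore distribute them among sets $W_1,\dots,W_L$, each of which tiles $\R$ by integer translations.

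If $I\subset W_\ell$ is one of these intervals, we call $C=a^jI$ a \emph{cell} with \emph{label} $\lambda(C)=(j,\ell)$. The cells form a locally finite partition of $\R\setminus\{0\}$. The cells with label $(j,\ell)$ also form a partition of the circle $\R/a^j\Z$.

Let $\Xi$ be the set of endpoints of the cells. It does not meet $\Q(a)$. Each $\xi\in\Xi$ is the right endpoint of one cell $C^-_\xi$ and the left endpoint of one cell $C_\xi^+$. If $\lambda(C^-_\xi)=(j,\ell)$, let $\kappa(\xi)$ be the left endpoint of the cell with the same label that follows $C^-_\xi$ on the circle. Thus
\begin{equation}\label{eq:kappa}
\lambda(C^+_{\kappa(\xi)})=\lambda(C^-_\xi)=(j,\ell)\qquad\text{and}\qquad\kappa(\xi)-\xi\in a^j\Z\;.
\end{equation}
The map $\kappa$ is a permutation of $\Xi$ that commutes with multiplication by $a$. It induces a permutation of the finite set $\Xi/a^{\Z}$.

If the class of $\xi$ has period $n$, then $\kappa^n(\xi)=a^r\xi$ for some $r\in\Z$. By~\eqref{eq:kappa}, $(a^r-1)\xi\in\Gamma$. Since $\xi\notin\Q(a)$, we must have $r=0$. So the cycles of $\kappa$ are finite, they are finitely many up to dilation, and no cycle contains two points in the same dilation class.

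We can thus mark one point in each cycle, in a dilation invariant way. We can also choose numbers $\delta_\xi>0$ that are constant on cycles, satisfy $\delta_{a\xi}=a\delta_\xi$, and are less than half the length of both $C_\xi^-$ and $C_\xi^+$. The \emph{windows} $[\xi-\delta_\xi,\xi+\delta_\xi]$ are then disjoint.

\subsubsection*{Smoothing}

Let $\vartheta:[-1,1]\to[0,\pi/2]$ be smooth, equal to $0$ on $[-1,-1/2]$ and to $\pi/2$ on $[1/2,1]$. Let $u$ be a smooth unimodular function on $[-1,1]$, equal to $\rmi$ on $[-1,1/2]$ and to $1$ near $1$. Put $u_\xi=u$ if $\xi$ is marked, and $u_\xi=1$ otherwise. For a cell $C=[\xi,\xi')$, define $h_C$ by
\[
h_C(\xi+\delta_\xi t)=u_\xi(t)\sin\vartheta(t)\;,\qquad h_C(\xi'+\delta_{\xi'}t)=\cos\vartheta(t)\;,\qquad|t|\le1\;,
\]
with $h_C=1$ between the two windows and $h_C=0$ elsewhere. Then $h_C\in C_c^\infty(\R\setminus\{0\})$ and $h_{aC}=h_C(\cdot/a)$. We define $\psi^\ell\in\mcs_0$ by
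\[
\hat\psi^\ell=\sum_{\lambda(C)=(0,\ell)}h_C\;.
\]

The Fourier series $f_{j,\ell}(\xi)=a^{-j/2}\sum_kc^\ell_{j,k}\rme^{-2\pi\rmi ka^{-j}\xi}$ identify $\ell^2$ unitarily with $\bigoplus_{j,\ell}L^2(\R/a^j\Z)$. Under this identification,
\[
g:=\hat{S_\Psi c}=\sum_Cf_{\lambda(C)}\,h_C\;.
\]
On the part of a cell $C$ that lies outside the windows, we have $g=f_{\lambda(C)}$. Now consider a cycle $\xi_0,\dots,\xi_{n-1}$, where $\xi_{r+1}=\kappa(\xi_r)$ and $\xi_0$ is marked. Let $\delta$ be the common value of the $\delta_{\xi_r}$, and set
\[
x_r(t)=f_{\lambda(C^-_{\xi_r})}(\xi_r+\delta t)\;,\qquad y_r(t)=g(\xi_r+\delta t)\;,\qquad|t|\le1\;.
\]
By~\eqref{eq:kappa},
\[
y(t)=\bigl(\cos\vartheta(t)\,I+\sin\vartheta(t)\,J_n(u(t))\bigr)\,x(t)\;.
\]
For each $t$, either $u(t)=\rmi$ or $\cos\vartheta(t)=0$. By~\eqref{eq:det} and~\eqref{eq:quadrature}, the determinant has modulus at least $2^{(1-n)/2}$. Only finitely many $n$ occur, so these matrices and their inverses are uniformly bounded.

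The windows and the remaining parts of the cells partition the line. Each circle with label $(j,\ell)$ is likewise partitioned by the remaining parts of its cells and by the windows at their right endpoints. Therefore $S_\Psi$ is unitarily equivalent to the direct sum of an identity and of the multiplications by the above matrices. It is thus an isomorphism.\qed

\subsection{Proof of Theorem~\ref{thm:tile}}
\label{app:tile}

We start from a set that fails to be a tile on two short intervals. We then correct it along augmenting paths, as in matching theory. Put
\[
q=\frac1{a-1}\;,\qquad q'=-(L-1)q\;,\qquad\sigma_k=a+\dots+a^k\;.
\]
We shall use repeatedly the telescoping relations
\[
qa^{j+1}=qa^j+a^j\qquad\text{and}\qquad\sigma_k=qa^{k+1}-qa\;.
\]

\subsubsection*{Nodes, arrows and moves}

Let $B_0=[q,aq)\cup[aq',q')$ and $B_j=a^jB_0$. The two intervals of $B_0$ have lengths $1$ and $L-1$. A \emph{node} of scale $j$ is a pair $(j,\eta)$, where $j\ge0$ is an integer and $\eta$ is a real number taken modulo $a^j\Z$. For $\xi\in B_j$ and any $j'\ge0$, there is an \emph{arrow through $\xi$} from $(j,\xi)$ to $(j',\xi)$. A \emph{walk} is a finite sequence of consecutive arrows. Any walk can be shortened to one with the same ends and distinct nodes.

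\begin{lem}\label{lem:climb}
For every real $x$ and $k\ge1$, there is a walk from $(0,x)$ to $(0,x+\sigma_k)$ whose nodes have scales at most $k$. If $L\ge2$, there is also a walk from $(0,x)$ to $(0,x-(L-1)\sigma_k)$.
\end{lem}
\begin{proof}
Take $\xi\in[q,aq)$ congruent to $x$ modulo $1$. Then
\[
\xi+\sigma_j\in qa^{j+1}+[-1,0)\subset B_j\;,
\]
and $\xi+\sigma_j$ is congruent to $\xi+\sigma_{j-1}$ modulo $a^j$, with $\sigma_0=0$. We use the arrows through $\xi,\xi+\sigma_1,\dots,\xi+\sigma_k$. For the second walk, take $\xi\in[aq',q')$ and note that $\xi-(L-1)\sigma_j\in q'a^{j+1}+[0,L-1)\subset B_j$.
\end{proof}

Let $\epsilon>0$ be small and transcendental, and let $K=[-a\epsilon,-\epsilon)$. For a node $v=(j,\eta)$ and a set $Z\subset K$, write
\[
[v;Z]=\Per\1_{a^{-j}(\eta+Z)}\;.
\]
This does not depend on the representative $\eta$. Let $t\ge0$ be an integer, with $t=0$ when $L\ge2$. Our starting set is
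\[
W^0=[q-\epsilon,\,aq-a\epsilon)\;\cup\;a^{-t}[aq'-a\epsilon,\,q'-\epsilon)\;.
\]
For $L=1$, the second interval is $a^{-t}K$. The dilates of $W^0$ partition $\R\setminus\{0\}$, and
\begin{equation}\label{eq:defect}
\Per\1_{W^0}=L+[s;K]-[\tau;K]\;,\qquad\text{where}\quad s=(t,q')\;,\quad\tau=(0,q)\;.
\end{equation}

A \emph{move} replaces a part of the current set by one of its dilates. After a move, the dilates of the set still partition $\R\setminus\{0\}$. The move with \emph{shape} $Z\subset K$ along an arrow from $v=(j,\xi)$ to $v'=(j',\xi)$ through $\xi$ replaces $a^{-j}(\xi+Z)$ by $a^{-j'}(\xi+Z)$. It adds $[v';Z]-[v;Z]$ to the periodization.

All the endpoints produced below have the form $c+c'\epsilon$ with $c,c'\in\Q(a)$ and $c'\ne0$. As $a$ is algebraic, they do not belong to $\Q(a)$. So it is enough to reach $\Per\1_W=L$ by finitely many moves.

\begin{lem}\label{lem:disjoint}
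\begin{enumerate}[label=(\roman*)]
\item Let $X\subset\R\setminus\{0\}$ be finite. For $\epsilon$ small enough, the sets $a^{-k}(\xi+K)$, with $(k,\xi)\in\Z\times X$, are pairwise disjoint.
\item Let $\xi\in B_j$ with $j\ge0$ and $(j,\xi)\ne\tau$. For $\epsilon$ small enough, $a^{-j}(\xi+K)\subset W^0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The ratios $a^{-k}\xi/(a^{-k'}\xi')$ do not accumulate at $1$. So, for small $\epsilon$, two of these sets can meet only if $a^{-k}\xi=a^{-k'}\xi'$. In that case $a^{-k}K$ meets $a^{-k'}K$, which forces $k=k'$ and $\xi=\xi'$.

(ii) This is clear if $a^{-j}\xi$ is interior to $B_0$. If $a^{-j}\xi=q$, then $j\ge1$ and the set lies in $[q-\epsilon,q)$. If $a^{-j}\xi=aq'$, then $L\ge2$ and the set lies in $[aq'-a\epsilon,aq')$.
\end{proof}

\subsubsection*{The case $L\ge2$}

The numbers $1,\sigma_1,\sigma_2,\dots$ generate the additive group $\Z[a]$, and $-\sigma_k=(L-2)\sigma_k-(L-1)\sigma_k$. By assumption, $q-q'=Lq\in\Z[a]$. Lemma~\ref{lem:climb} therefore gives a walk from $s$ to $\tau$, and we may assume that its nodes are distinct. Its arrows go through distinct points, and none of them starts at $\tau$.

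By Lemma~\ref{lem:disjoint}, for small $\epsilon$ the moves with shape $K$ along these arrows remove disjoint subsets of $W^0$. Their total effect on the periodization telescopes to $[\tau;K]-[s;K]$. By~\eqref{eq:defect}, the resulting set is a generic $L$-tile.

\subsubsection*{The case $L=1$: preliminary walks}

Now $q\in\Z[a]$, $B_0=[q,aq)$ and $s=(t,0)$. If $a$ is an integer, then $a=2$, and $W^0$ with $t=0$ is already a tile. We assume from now on that $a$ is not an integer. Then $\Z[a]$ is dense in $\R$, since it contains the powers of $a-\lfloor a\rfloor$. Put $m=\lceil q\rceil$.

\begin{lem}\label{lem:pure}
Let $d\ge1$ and $\gamma\in\Z+\Z a+\dots+\Z a^d$. For all large integers $t$ and every real $x$, there is a walk from $(0,x)$ to $(0,x+\gamma+dma^t)$. Each of its nodes either has scale at most $d$ or is of the form $(t,\xi)$ with $\xi\in B_0$.
\end{lem}
\begin{proof}
Let $1\le k\le d$, and start from any node $(0,\xi)$ with $\xi\in B_0$. Go to $(t,\xi)$. For large $t$ we have $\xi+ma^t\in B_t$, so we can go on to $(k,\xi+ma^t)$. There is an integer $b_k$ such that $\xi+ma^t-b_ka^k\in B_k$, and $b_k=ma^{t-k}+O(1)$ uniformly in $\xi$. The arrow through this point leads to $(0,\xi+ma^t-b_ka^k)$.

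Doing this for $k=1,\dots,d$ takes us from $(0,x)$ to $(0,x+dma^t-\sum_kb_ka^k)$. Write $\gamma=\sum_{k=0}^d\gamma_ka^k$ and $c_k=b_k+\gamma_k$. For large $t$, we have $c_1\ge\dots\ge c_d\ge c_{d+1}:=0$. Since
\[
\sum_{k=1}^dc_ka^k=\sum_{k=1}^d(c_k-c_{k+1})\sigma_k\;,
\]
Lemma~\ref{lem:climb} allows us to add this number.
\end{proof}

To remove the term $dma^t$, we need negative frequencies. Every node of scale $j$ can be written uniquely as $(j,qa^j+\nu)$ with $\nu\in[-a^j,0)$. The arrows leaving it go through $qa^{j+1}+\nu$. In particular, there are arrows
\begin{equation}\label{eq:column}
(j,qa^j+\nu)\to(j+1,qa^{j+1}+\nu)\to(j+2,qa^{j+2}+\nu)\to\cdots\;,
\end{equation}
which form the \emph{column} of $\nu$. For each $j'\ge0$, we add to the graph a \emph{long arrow with parameter $\nu$} from $(j,qa^j+\nu)$ to $(j',\nu)$. The dilation $(j,\eta)\mapsto(j+1,a\eta)$ maps arrows to arrows and long arrows to long arrows.

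\begin{lem}\label{lem:cycle}
For every integer $n\ge1$, there is a cycle of arrows and long arrows, with distinct nodes, that contains a long arrow with parameter $-n$ ending at $(0,0)$. It can be chosen so that all its long arrows start at the highest scale that it visits.
\end{lem}
\begin{proof}
In this proof, walks may use long arrows. Let $r$ be so large that $a^r+1\le a^{r+1}$. Write a node $(0,x)$ as $(0,q+\nu)$ with $\nu\in[-1,0)$. Follow its column up to scale $r-1$, and then take the arrow through $qa^r+\nu$ to scale $r+1$. We arrive at $(r+1,qa^{r+1}+\nu-a^r)$, where $\nu-a^r\in[-a^{r+1},0)$. A long arrow then leads to
\[
(0,\nu-a^r)=(0,x-q-a^r)\;.
\]

Let $\gamma\in\Z[a]$, and choose $d\ge1$ so that $\gamma$ and $q$ belong to $\Z+\dots+\Z a^d$. Apply Lemma~\ref{lem:pure} to $\gamma+dmq$, with a large $r$ in the role of $t$, and then repeat the above step $dm$ times. This gives a walk from $(0,x)$ to $(0,x+\gamma)$. By dilation, there is a walk from $(j,x)$ to $(j,x+a^j\gamma)$ for all $j\ge0$, $x\in\R$ and $\gamma\in\Z[a]$.

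Choose $j\ge1$ with $a^j\ge n$. By density, there is $\xi\in B_0\cap(-n+a^j\Z[a])$. We can walk from $(0,0)$ to $(0,\xi)$, then to $(j,\xi)$, and then to $(j,qa^j-n)$. Let $J$ be the highest scale of this walk. Prolong the walk along the column of $-n$ up to scale $J$. Replace each of its long arrows by a piece of column up to scale $J$, followed by a long arrow with the same parameter and the same end. Shorten the walk so that its nodes are distinct. Finally, close it with the long arrow from $(J,qa^J-n)$ to $(0,-n)=(0,0)$.
\end{proof}

\subsubsection*{The case $L=1$: construction of the tile}

Fix $d\ge1$ with $q\in\Z+\dots+\Z a^d$, and take the cycle of Lemma~\ref{lem:cycle} for $n=dm$. Let $\mathcal C$ be its image under $t$ dilations, where $t>d$ is large. The nodes of $\mathcal C$ have scales at least $t$. One of its long arrows has parameter $\nu_*=-na^t$ and ends at $s$.

By Lemma~\ref{lem:pure}, there is a walk $\mathcal P$ from $(0,\nu_*)$ to $\tau$ with distinct nodes and no long arrows. For large $t$, it has no node in common with $\mathcal C$. Indeed, a common node would be of the form $(t,\xi)$ with $\xi\in B_0$. The original cycle would then contain $(0,a^{-t}\xi)$, with $0<a^{-t}\xi<a^{1-t}q$. This is impossible for large $t$, because that cycle is finite and does not depend on $t$.

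We now fix $t$. Let $J$ be the highest scale of $\mathcal C$, and let $\mathcal N$ be the set of parameters of its long arrows. These arrows start at distinct nodes of scale $J$, so their parameters are distinct. Take $\epsilon=\epsilon_0a^{-r}$, with $\epsilon_0>0$ transcendental and $r$ a large integer. For each $\nu\in\mathcal N$, there is an integer $k_\nu$ such that $a^{-k_\nu}\nu/\epsilon\in(-a,-1)$. This ratio does not depend on $r$, while $k_\nu\to\infty$ as $r\to\infty$. So, for large $r$, we have $k_\nu>J$ and
\[
H_\nu:=a^{-k_\nu}(\nu+K)\subset K\;.
\]
By Lemma~\ref{lem:disjoint}(i), the sets $H_\nu$ are disjoint. Put $Z=K\setminus\bigcup_\nu H_\nu$. We perform the following moves on $W^0$.

\begin{enumerate}[label=(\alph*)]
\item Along each ordinary arrow of $\mathcal C$, we perform the move with shape $K$.
\item For each long arrow of $\mathcal C$, from $v=(J,qa^J+\nu)$ to $v'=(j',\nu)$, we perform the moves with shape $K$ along the column~\eqref{eq:column} from scale $J$ to scale $k_\nu$. They add $[\tau;H_\nu]-[v;K]$ to the periodization. We also replace $a^{-t}H_\nu$ by its dilate $a^{-j'}(\nu+K)$, which adds $[v';K]-[s;H_\nu]$.
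\item The set $a^{-t}(\nu_*+K)$ was inserted in (b). We replace its subset $a^{-t}(\nu_*+Z)$ by $\nu_*+Z$, which adds $[(0,\nu_*);Z]-[s;Z]$.
\item Along each arrow of $\mathcal P$, we perform the move with shape $Z$.
\end{enumerate}

Let us check that these moves are possible for large $r$. On the negative half-line, the sets $a^{-t}H_\nu$ are disjoint subsets of $a^{-t}K\subset W^0$, and (c) removes part of a set inserted earlier.

On the positive half-line, the arrows used in (a), (b) and (d) start at distinct nodes, none of which is $\tau$. The arrow starting at $(k,qa^k+\nu)$ removes a subset of $aq+a^{-k}(\nu+K)$. Here $\nu$ ranges over a finite set of negative numbers that does not depend on $\epsilon$. So the removed sets are disjoint, by Lemma~\ref{lem:disjoint}(i). For (a) and (d), they lie in $W^0$ by Lemma~\ref{lem:disjoint}(ii). For (b), we have $1\le J\le k<k_\nu$ and $\nu\ge-a^J$. Thus $a^{-k}(\nu+K)$ lies in $[-1-\epsilon,0)$ and in $a^{k_\nu-k}K$. It is therefore contained in $[-1-\epsilon,-a\epsilon)$, and the removed set lies in $[q-\epsilon,aq-a\epsilon)\subset W^0$.

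It remains to add up the changes. The terms $[v';K]-[v;K]$ cancel around $\mathcal C$, so (a) and (b) add $[\tau;K\setminus Z]-[s;K\setminus Z]$. The contributions of (c) and (d) telescope to $[\tau;Z]-[s;Z]$. The total is $[\tau;K]-[s;K]$. By~\eqref{eq:defect}, the resulting set $W$ satisfies $\Per\1_W=1$, and it is a generic $1$-tile.\qed

\end{document}
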